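\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem*{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}

\title{Stable classification of manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $M$ be any manifold, open or closed, with finitely generated fundamental group. We prove that $M\times\R^k$ has a complete metric of positive Ricci curvature for large $k$ if and only if $\pi_1(M)$ is virtually nilpotent. Thus, when the fundamental group is finitely generated, Milnor's growth theorem is the only restriction that nonnegative Ricci curvature places on the homotopy type of a complete manifold.
\end{abstract}
\maketitle

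\section{\bf Introduction}

Which manifolds carry a complete metric with nonnegative Ricci curvature? In dimension three there are very few. Extending work of Schoen and Yau \cite{SY}, Liu \cite{L} proved that a noncompact one is diffeomorphic to $\R^3$ unless its universal cover splits off a line. In higher dimensions, Sha and Yang \cite{ShY1} found examples of infinite topological type. Bru\`e, Naber and Semola \cite{BNS} disproved Milnor's conjecture that the fundamental group is finitely generated, and Wu and Yan \cite{WY} have recently given counterexamples in dimensions four and five.

The classical restriction valid in all dimensions is the following.

\begin{theorem}[Milnor \cite{Mi}, Gromov \cite{G}]\label{thm1}
Every finitely generated subgroup of the fundamental group of a complete manifold with nonnegative Ricci curvature is virtually nilpotent.
\end{theorem}

Wei \cite{We} and Wilking \cite{Wi} showed that every finitely generated virtually nilpotent group occurs. This gives some manifolds for each group, but does not say which homotopy types occur with it. Results of Nash \cite{N} and B\'erard-Bergery \cite{BB} provide further examples among bundles and products. Belegradek and Wei \cite{BW} proved that $M\times\R^k$ has a complete metric of positive Ricci curvature for large $k$ when $M$ is a vector bundle over a closed manifold of nonnegative Ricci curvature, or over certain iterated bundles with almost nonnegative Ricci curvature. In all these results $M$ is assembled from pieces that already satisfy a curvature condition.

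We show that no hypothesis on $M$ is needed beyond the one in Theorem \ref{thm1}. In the statements, manifolds are smooth, connected, second countable and without boundary.

\begin{theorem}\label{thm2}
Let $M^n$ be a manifold, open or closed, whose fundamental group $\Gamma$ is finitely generated. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is virtually nilpotent.
\item For some $k$, $M\times\R^k$ has a complete metric with $\Ric\geq0$.
\item For all large $k$, $M\times\R^k$ has a complete metric with $\Ric>0$.
\end{enumerate}
Moreover, in $(3)$ it suffices that $k\geq k_0$, where $k_0$ depends only on $n$ and $\Gamma$.
\end{theorem}

For example, $M$ may be the connected sum of a torus with a simply connected manifold, or the mapping torus of an arbitrary diffeomorphism of a simply connected manifold. A single $k$ works for all simply connected $n$-manifolds, including all those of infinite topological type. The Euclidean factor cannot be dropped, as the Whitehead manifold shows \cite{L}.

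\begin{cor}
A connected CW complex with finitely generated fundamental group is homotopy equivalent to a complete manifold of nonnegative (or positive) Ricci curvature if and only if it has the homotopy type of a countable finite dimensional complex and its fundamental group is virtually nilpotent.

Moreover, there is an integer $N$ such that every countable abelian group is $\pi_2$ of a complete simply connected $N$-manifold with positive Ricci curvature.
\end{cor}

\noindent\emph{Proof of the corollary.}
The conditions are necessary by Theorem \ref{thm1}. Conversely, a countable complex of dimension $d$ is homotopy equivalent to a locally finite polyhedron of dimension $d$ \cite{Wh}, hence to an open subset of $\R^{2d+1}$. Apply Theorem \ref{thm2} to this open set. For the last statement, use three dimensional Moore spaces and the uniformity of $k_0$. \qed

\medskip

As far as we know, the corollary is new even for simply connected complexes. We do not treat infinitely generated fundamental groups, and we make no attempt to find a good value of $k_0$.

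The proof starts from the examples of Wei and Wilking and removes submanifolds of codimension at least three until the homotopy type of $M$ is reached. Several ingredients come from earlier work. Paying for a neck with the concavity of a small sphere factor is the idea behind the surgeries of Sha--Yang \cite{ShY1,ShY2}, Anderson \cite{A} and Wraith \cite{Wr}. Small warped spheres were used to change topology locally by Hupp, Naber and Wang \cite{HNW}. Their relation to weighted Ricci curvature is explained by Lott \cite{Lo}, and surgery for weighted Ricci curvature was studied by Reiser and Tripaldi \cite{RT}. The topological step uses arguments of Mazur \cite{Ma} and Wall \cite{W1,W2}. What we add is a way to remove an arbitrary, possibly noncompact, submanifold while keeping the boundary convex. The operation can therefore be repeated, and its estimates allow a single sphere to close up the boundary at the end.

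\section{\bf Proof of the theorem}

\noindent\emph{Proof of Theorem \ref{thm2}.}
Clearly (3) implies (2), and (2) implies (1) by Theorem \ref{thm1}. From now on $\Gamma$ is virtually nilpotent.

For a metric $g$ and a positive function $h$, write
$$\Ric_h=\Ric-q\,\frac{\nabla^2h}{h},$$
where the integer $q$ is fixed below. This tensor depends on $h$ only through $d\log h$. Second fundamental forms are taken with the sign for which a Euclidean ball has $\II>0$. We will construct a manifold $B\simeq M$ with strictly convex boundary and $\Ric_h>0$. We then place over $B$ a bundle of $q$-spheres of radius about $h$, collapsed along $\partial B$. The radius must be smaller than all the scales in the geometry of $B$, and it can only decay polynomially. For this reason we keep polynomial bounds throughout.

\subsection*{The topological reduction}
Let $\Gamma_0\subset\Gamma$ be a torsion free nilpotent normal subgroup of finite index. Put $Q=\Gamma/\Gamma_0$, and let $G$ be the Mal'cev completion of $\Gamma_0$. Automorphisms of $\Gamma_0$ extend to $G$, so $\Gamma$ embeds in an extension of $Q$ by $G$. A maximal compact subgroup of this extension maps isomorphically to $Q$. Thus $\Gamma\subset G\rtimes Q$ acts on $G$ by affine maps.

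Let $F$ be the Stiefel manifold of orthonormal $|Q|$-frames in $\R^{|Q|+n+3}$, with its normal homogeneous metric. It is $(n+2)$-connected and has positive Ricci curvature. The group $Q$ acts freely and isometrically on $F$ by permuting the vectors. Hence
$$Y=(G\times F)/\Gamma$$
is a closed manifold with $\pi_1(Y)=\Gamma$ and $\pi_i(Y)=0$ for $2\le i\le n+2$. By obstruction theory there is a map $M\to Y$ inducing an isomorphism on $\pi_1$. It is $2$-connected because $\pi_2(Y)=0$. We fix
$$q=\max(n,\dim Y,3)+1 .$$

The first lemma is Mazur's theorem \cite{Ma}. We include the argument because we need it for open manifolds.

\begin{lemma}\label{stable}
Let $N\to N'$ be a homotopy equivalence between manifolds of dimension at most $d$ which preserves the stable tangent bundle. Then $N\times\R^{D-\dim N}$ and $N'\times\R^{D-\dim N'}$ are diffeomorphic for $D\geq2d+3$.
\end{lemma}

\begin{proof}
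Call the products $P$ and $P'$. There are fibrewise isomorphisms $\alpha:TP\to TP'$ and $\alpha':TP'\to TP$ which are mutually inverse up to homotopy of such bundle maps. Both manifolds are exhausted by compact domains with spines of dimension at most $d$.

On such a domain, any bundle map to $TP$ or $TP'$ is homotopic to the differential of an immersion, and immersions with homotopic differentials are regularly homotopic. This is the Smale--Hirsch theorem; see \cite{EM}. Since $D\ge 2d+3$, general position on the spine, followed by shrinking towards it, turns immersions into embeddings and regular homotopies between embeddings into isotopies.

Embed a domain $C_1\subset P$ into a domain $C_1'\subset P'$ in the class of $\alpha$. Then embed $C_1'$ into $P$ in the class of $\alpha'$. The composite is isotopic to the inclusion of $C_1$, and by isotopy extension we may assume that it is the inclusion. Continuing, we get embeddings $C_1\to C_1'\to C_2\to C_2'\to\cdots$ of exhausting domains, such that the composite of any two consecutive ones is an inclusion. They define a diffeomorphism.
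\end{proof}

\begin{lemma}\label{top}
There are an integer $l_0=l_0(n,\Gamma)$ and open sets
$$Y\times\R^{l_0}=V_q\supset V_{q-1}\supset\dots\supset V_2\simeq M$$
such that $\Sigma_c=V_c\setminus V_{c-1}$ is a properly embedded submanifold of $V_c$ of codimension $c$, for $3\le c\le q$.
\end{lemma}

\begin{proof}
We first find complexes $M=L_2\subset L_3\subset\dots\subset L_q\simeq Y$, where $L_c$ is obtained from $L_{c-1}$ by attaching countably many $c$-cells. Attach cells of dimensions $3,\dots,q-1$ so that $L_{q-1}\to Y$ is $(q-1)$-connected. The relative chain complex of the universal covers is free over $\mathbb Z\Gamma$, vanishes above degree $q$, and is exact below degree $q$. So $\pi_q(Y,L_{q-1})$ is a countably generated projective module. By Eilenberg's swindle it becomes free after we wedge countably many $(q-1)$-spheres to $L_{q-1}$. Attaching $q$-cells along a basis gives $L_q\simeq Y$.

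Now let $V$ be a manifold homotopy equivalent to $L_c$. Choose a manifold $U\simeq L_{c-1}$ of large dimension whose stable tangent bundle is the pull-back of that of $V$. A vector bundle over a Euclidean open set will do. Represent the attaching maps of the $c$-cells by disjoint embedded spheres in the boundary of $U\times\R\times(-\infty,0]$. We use the factor $\R$ to make the family locally finite.

Each cell trivializes the pull-back of $TV$ over its boundary sphere. This gives a normal framing for which the identification of stable tangent bundles extends over the corresponding $c$-handle \cite[Chapter 1]{W2}. Attach these handles, and let $V^+$ be the interior of the result. The open cocores form a properly embedded submanifold of $V^+$ of codimension $c$, whose complement is homotopy equivalent to $L_{c-1}$. By Lemma \ref{stable}, $V^+$ and $V$ become diffeomorphic after multiplication by Euclidean spaces.

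Apply this for $c=q,\dots,3$, starting with $V=Y$. At each step, multiply the sets already constructed by the new Euclidean factor. All dimensions are bounded in terms of $q$.
\end{proof}

Since $q\geq n$, there is a vector bundle $\xi$ of rank $q+1$ over $V_2$ such that $TV_2\oplus\xi$ corresponds stably to $TM$. By Lemma \ref{stable} it suffices to prove the following.
\begin{equation}\label{goal}
\text{For } l\geq l(n,\Gamma),\quad \xi\times\R^{l-l_0-1}\text{ has a complete metric with }\Ric>0.
\end{equation}

\subsection*{Domains and gauges}
Let $K\ge1$ and $l>l_0+1$ be integers, to be chosen at the very end. Put
$$B_q=Y\times\{x\in\R^l:x_l\geq0\},\qquad s=|x|.$$
We construct closed domains $B_q\supset\dots\supset B_2$ with smooth boundary such that
\begin{equation}\label{Bc}
B_c\cong V_c\times\R^{l-l_0-1}\times[0,\infty).
\end{equation}
Given $B_c$, let $S\subset B_c$ correspond to $\Sigma_c\times\R^{l-l_0-1}\times[0,\infty)$. Choose a closed collar $\partial B_c\times[0,10]$, with coordinate $t$, in which $S$ is a product. Choose a closed tubular neighborhood $\{|v|\le10\}$ of $S$ which is also a product in the collar. Here $v$ is the fibre variable in a Euclidean vector bundle $\pi:E\to S$. We fix a metric connection $D$ on $E$.

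Remove $\{|v|<1\}$ from $B_c$. The result has a corner, with normal coordinates $z=(z_1,z_2)=(|v|-1,t)$. We obtain $B_{c-1}$ by keeping only the part $m(z)\geq0$ near the corner, where
$$m(z)=z_2+\phi(z_1-z_2).$$
Here $\phi(u)=\min(u,0)$ for $|u|\geq1$, and $\phi'(u)=(1+e^{u/(1-u^2)})^{-1}$ for $|u|<1$. The partial derivatives $m_1=\phi'$ and $m_2=1-\phi'$ are nonnegative, and
\begin{equation}\label{phi}
-\phi''\geq m_1m_2 .
\end{equation}
For any manifold $W$ with boundary, rounding the corner of $W\times[0,\infty)$ gives $(\operatorname{int}W)\times[0,\infty)$. So \eqref{Bc} holds for $B_{c-1}$.

We make these choices compatibly with $s$. Start with closed intervals $I_j\subset(j,j+1)$ of positive length, $j\geq1$. At each step use Sard's theorem to shrink them to intervals of regular values of the proper function $s$ on $\partial B_c$, $S$ and $\partial S$. Then take the collar and the tube thin, and tangent to the level sets of $s$ near $s^{-1}(I_j)$. Every collar line or tube fibre meeting $s^{-1}(I_j)$ then lies in a level set. This property persists when the intervals are shrunk later.

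For the final intervals, fix smooth nonincreasing functions $\chi_j$ equal to $1$ to the left of $I_j$ and to $0$ to its right. A \emph{gauge} is a function $\rho$ on $B_q$ of the form
$$\frac1\rho=\sum_{j\geq1}c_j\chi_j(s),\qquad c_j>0,\quad\sum c_j\le\frac12 .$$
A gauge is nondecreasing in $s$, constant for $s\le1$, and constant on all the collar lines and tube fibres. The derivatives of $1/\rho$ are locally bounded, independently of the gauge. Every continuous function on $B_q$ is dominated by some gauge.

We consider families of objects indexed by the gauge. All assertions about them are meant \emph{for large gauges}, that is, whenever $\rho\geq\rho_0$ pointwise, for a suitable continuous function $\rho_0$. The function $\rho_0$, and constants denoted by $C$, may depend on $K$, $l$ and all the choices above. In contrast,
\begin{center}
\emph{exponents, denoted by $a,a',A,\dots$, depend only on $n$ and $\Gamma$.}
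\end{center}
The exponent $a$ may increase from line to line.

Fix a product background metric on $B_q$. A family of tensors $T$ is \emph{moderate} if for each $j$ there is an exponent $a_j$ with $|\nabla^jT|\le\rho^{a_j}$ in the background metric. Every tensor independent of $\rho$ is moderate with all $a_j=1$. More generally, any locally bounded factor independent of $\rho$ is absorbed by one power of $\rho$. The families $\rho$, $1/\rho$ and $d\log\rho$ are moderate.

Sums, products, contractions and derivatives of moderate families are moderate. So are the inverse and the logarithm of a moderate symmetric matrix bounded below by $\rho^{-a}$, by the resolvent formula. A family of diffeomorphisms $\Phi$ is \emph{moderate} if the derivatives of $\Phi$ and $\Phi^{-1}$ satisfy bounds of the same kind and $\frac12\rho\le\rho\circ\Phi\le2\rho$. Pulling back by such a family preserves moderate tensors. In all these operations the dimension affects only constant factors. Thus the new exponents do not depend on $l$.

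A family $(g,h)$ on $B_c$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $g$ is complete, and $g$, $g^{-1}$ and $d\log h$ are moderate;
\item[(ii)] $\Ric_h\geq\rho^{-a}g$ on $B_c$, and $\II\geq\rho^{-a}g$ on $\partial B_c$;
\item[(iii)] $h\le C\rho^{-K}$.
\end{enumerate}
We use the same term on a domain with corners, imposing (ii) on each face. Admissibility is preserved by moderate diffeomorphisms.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Fix also $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=0$ and $\zeta'(0)=1$.

\subsection*{The initial metric}
The next lemma uses the metrics of Wei \cite{We}.

\begin{lemma}\label{start}
If $l\geq l(n,\Gamma,K)$, there is an admissible family on $B_q$.
\end{lemma}

\begin{proof}
Choose a $Q$-invariant inner product on the Lie algebra $\mathfrak g$ of $G$. Let $\mathfrak g=\mathfrak g^1\supset\mathfrak g^2\supset\cdots$ be the lower central series, and let $W_j$ be the orthogonal complement of $\mathfrak g^{j+1}$ in $\mathfrak g^j$. Write $r$ for the radius in $\R^l$, and put
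$$\lambda=(1+r^2)^{1/2},\qquad f=r\lambda^{-1/2}.$$
Let $g_r$ be the left invariant metric on $G$ obtained by multiplying lengths in $W_j$ by $\lambda^{1-2j}$. Its structure constants in an orthonormal frame are $O(\lambda^{-1})$, so its curvature is $O(\lambda^{-2})$. On $Y\times\R^l$ consider
$$g=dr^2+f^2g_{\mathbb S^{l-1}}+g_r+g_F,\qquad h=\delta\lambda^{-K},$$
where $\delta>0$ is a constant. We have $0<f'\le1$ and
$$-\frac{f''}{f}=\frac{6+r^2}{4\lambda^4}\geq\frac1{4\lambda^2},\qquad\frac{f'}{f}\geq\frac1{2r}.$$

Let $\mathcal S$ be the shape operator of the level sets of $r$. It equals $f'/f$ on the sphere, $-(2j-1)r\lambda^{-2}$ on $W_j$, and $0$ on $F$. The mixed Ricci terms vanish. Indeed, the divergence of $\mathcal S$ in a direction $X\in\mathfrak g$ is $\operatorname{tr}(\mathcal S\circ\operatorname{ad}_X)$, which is zero because $\operatorname{ad}_X$ raises the filtration. Along the level sets,
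$$\Ric_h=\Ric_{\rm level}-\mathcal S'-(\operatorname{tr}\mathcal S+qh'/h)\,\mathcal S .$$
Hence $\Ric_h$ is at least $-f''/f$ on the sphere, and equals $\Ric_F$ on $F$. On $\mathfrak g$ and in the radial direction it is at least
$$\Big(\frac{l-1}2-C_1\Big)\lambda^{-2}\qquad\text{and}\qquad\Big(\frac{l-1}4-C_1\Big)\lambda^{-2}$$
respectively, where $C_1$ depends only on $n,\Gamma,K$. For large $l$ we get $\Ric_h\geq C^{-1}\lambda^{-2}g$.

Pull back by the radial diffeomorphism $x\mapsto\rho x$, and restrict to $B_q$. Now $r=s\rho$ and $1\le\lambda\le\rho^2$. So (i) and the Ricci bound in (ii) hold. Note that $K$ enters $d\log h$ only as a constant factor. Take $\delta=(\min\rho)^{-K}$. Then (iii) holds, since $\rho$ is constant for $s\le1$ and $\lambda\geq\rho$ for $s\geq1$.

The boundary is totally geodesic by symmetry. Replace $g$ by $e^{2w}g$, where $w=-\rho^{-A}\zeta(x_l)$. This changes $\Ric_h$ by $O(\rho^{a-A})$ and gives $\II=\rho^{-A}|dx_l|\,g$. For large $A$ the family is admissible.
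\end{proof}

\subsection*{The model neck}
The point of the next lemma is that the curvature is positive in all directions, including those along the removed subspace. It is also as large as the second derivatives of the metric.

\begin{lemma}\label{model}
Let $3\le c\le q$ and $d\geq1$. On
$$\{(y,v)\in\R^d\times\R^c:\ t=y_d\geq0,\ r=|v|\geq1\}$$
there are a metric
$$g_*=(1+P_1)|dy|^2+(1+P_2)|dv|^2+P_3\,dr^2,\qquad P_i=P_i(r,t),$$
a function $0<h_*(r)\le1$ and a constant $\kappa>0$ with the following properties. The $P_i$ are independent of $t$ for $t\geq r$. The $j$-th derivatives of $P_i$ and $\log h_*$ are $O(r^{-1/2-j})$ for all $j\geq0$. Finally,
$$\Ric_{h_*}\geq\kappa r^{-5/2}g_*,\qquad \II\geq\kappa r^{-3/2}g_*\quad\text{on both faces.}$$
\end{lemma}

\begin{proof}
Let $f(u)$ solve $f''=\frac14f^{-3/2}$ with $f(0)=1$, $f'(0)=0$, and put $p=f'$. Then
$$1-p^2=f^{-1/2}=4ff'',\qquad f'''=-\frac{3pf''}{2f}.$$
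For small $\eta>0$, restrict $u$ to the half line where $p\geq-\eta/2$. Consider
$$du^2+f^2g_{\mathbb S^{c-1}},\qquad h_*=\Big(\frac{p+\eta}{1+\eta}\Big)^{(c-1)/q}.$$
In the radial direction, $\Ric_{h_*}$ equals
$$(c-1)\frac{f''}{f}\left[-1+\frac{3p}{2(p+\eta)}+\Big(1-\frac{c-1}q\Big)\frac{1-p^2}{4(p+\eta)^2}\right].$$
If $p\geq3\eta$, the bracket is at least $1/8$. If $-\eta/2\le p\le3\eta$, its first two terms are bounded and the last is positive of order $\eta^{-2}$. So the bracket is at least $1/8$ everywhere when $\eta$ is small. In the spherical directions, $\Ric_{h_*}$ equals
$$\frac{f''}{f}\left[4(c-2)-1-\frac{(c-1)p}{p+\eta}\right]\geq(3c-8)\frac{f''}{f}.$$
Here we use $c\geq3$. Both eigenvalues are thus at least a positive multiple of $f''/f=\frac14f^{-5/2}$.

Next add the term $e^{2\theta(1-p)}|dy|^2$, with $\theta>0$ small. The two eigenvalues above change by $O(\theta f^{-5/2})$. In the $y$ directions, $\Ric_{h_*}$ equals
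$$\theta\frac{f''}{f}\left[\Big(c-\frac52\Big)p+\frac{(c-1)(1-p^2)}{4(p+\eta)}\right]-d\,\theta^2(f'')^2 .$$
For small $\eta$ this bracket has a positive minimum on $-\eta/2\le p\le1$. So for small $\theta$ all eigenvalues are at least a positive multiple of $f^{-5/2}$. The face $p=-\eta/2$ is strictly convex, with principal curvatures $-p/f$ and $\theta f''$.

Choose an increasing coordinate $r(u)\in[1,\infty)$ with $r=f$ for large $u$. There $du^2=dr^2/(1-r^{-1/2})$, and the decay estimates follow.

The face $t=0$ is still totally geodesic. Multiply the metric by $e^{2w}$, where $w=-\theta_1r^{-1/2}\zeta(t/r)$. The principal curvatures of this face become comparable to $\theta_1r^{-3/2}$. The tensor $\Ric_{h_*}$ changes by $O(\theta_1r^{-5/2})$, and the second fundamental form of the other face by $O(\theta_1)$. Take $\theta_1>0$ small.
\end{proof}

\subsection*{Removing a submanifold}
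We need two preparatory facts. The first is a quantitative form of convexity near a face.

\begin{lemma}\label{convex}
Let $(g,h)$ be admissible, and let $t\geq0$ be a defining function of a face which does not depend on $\rho$. There is an exponent $a$ such that, for every large $A$, the function $x=\rho^At$ satisfies
$$-\nabla^2x\geq\rho^{A-a}g-\rho^{-1}dx^2,\qquad|dx|\le\rho^{A+a}\qquad\text{on }\{x\le2\}.$$
\end{lemma}

\begin{proof}
On vectors tangent to the face, $-\nabla^2t=|dt|\,\II$. As $\nabla^2t$ is moderate, the Cauchy--Schwarz inequality gives $-\nabla^2t\geq4\rho^{-a}g-\rho^{a'}dt^2$ at points of the face. For large $A$ the same holds on $\{x\le2\}$, with $3$ in place of $4$ and a larger $a'$. Now
$$\rho^{-A}\nabla^2x=\nabla^2t+2A\,dt\cdot d\log\rho+O(t\rho^{a'}),$$
where the dot denotes the symmetric product. Using Cauchy--Schwarz again,
$$-\rho^{-A}\nabla^2x\geq2\rho^{-a}g-\rho^{a''}dt^2,$$
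with $a''$ independent of $A$. Substitute $dt=\rho^{-A}(dx-Ax\,d\log\rho)$ and take $A$ large. The bound on $|dx|$ follows from the same identity.
\end{proof}

The second fact adapts the metric to the tube that was fixed in advance. Write $g_S$ for the metric induced on $S$.

\begin{lemma}\label{straight}
After pulling back an admissible family on $B_c$ by moderate diffeomorphisms, we may assume that $g=g_S\oplus|dv|^2$ at the points of $S$.
\end{lemma}

\begin{proof}
Suppose first that $S$ meets $\partial B_c$ orthogonally. For $v\in E_y$, let $-L_yv$ be its $g$-orthogonal projection to $T_yS$. The bundle map $L$ is moderate. Put $R=\rho^{-A}$, and consider the horizontal lift to $E$ of $\chi(|v|/R)L_yv$. By orthogonality, this vector field is tangent to $\partial B_c$.

In the variables $(y,v/R)$ the field is moderate, and its $C^1$ norm is $O(\rho^{a-A})$. For large $A$, Gronwall's inequality applied to the variational equations shows that its time one map and the inverse have moderate derivatives. Since $|d\log\rho|\le\rho^2$, the map changes $\rho$ by a factor less than $2$. It fixes $S$, and its differential there sends $v$ to $v+L_yv$. After pulling back, the fibres of $E$ are orthogonal to $S$.

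Along $S$ we now have $g|_E=\langle H\cdot,\cdot\rangle$, where $H$ and $H^{-1}$ are moderate. Take the time one map of the vertical field $-\frac12\chi(|v|)(\log H)v$. On each Euclidean fibre, this field has Lipschitz constant at most $C_\chi a\log\rho$, where $C_\chi$ depends only on $\chi$. The factor in Gronwall's inequality is therefore at most $\rho^{C_\chi a}$, and this map is also moderate. Its differential on $E$ along $S$ is $H^{-1/2}$, as required.

In general, apply the first construction beforehand to $\partial B_c$ and its collar, in place of $S$ and its tube. Then $\partial_t$ is orthogonal to $\partial B_c$. Since $\partial_t$ is tangent to $S$, we are in the case already treated.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{drill}
Let $3\le c\le q$. If $B_c$ has an admissible family, then so does $B_{c-1}$.
\end{lemma}

\begin{proof}
We assume the conclusion of Lemma \ref{straight}, and use the model of Lemma \ref{model} with $d=\dim S$. Let $\epsilon\ll R$ be negative powers of $\rho$, to be chosen. They are constant on the fibres of $E$. On the collar of $\partial S$ in $S$, put $\tau=t/|dt|_{g_S}$. On the complement of $\{|v|<\epsilon\}$ define
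\begin{align*}
g'&=g+\chi(|v|/R)\big(P_1\,\pi^*g_S+P_2\,|Dv|^2+P_3\,(d|v|)^2\big),\\
\log h'&=\log h+\chi(|v|/R)\log h_*(|v|/\epsilon).
\end{align*}
The $P_i$ are evaluated at $(|v|/\epsilon,\tau/\epsilon)$. They do not depend on $\tau$ when $\tau\geq|v|$, so for small $R$ the formula extends beyond the collar.

Consider a point $(y_0,v_0)$ with $\epsilon\le r=|v_0|\le R$, and put $\mu=(\epsilon/r)^{1/2}$ there. Take a chart of $S$ and an orthonormal frame of $E$ from a fixed locally finite family, with $t$ as a coordinate near $\partial S$. Make a linear change of the coordinates on $S$ so that $g_S(y_0)$ is Euclidean. Near $\partial S$ we take the last coordinate to be $t/|dt|_{g_S}(y_0)$. Finally, dilate all coordinates by $1/r$ and multiply the metrics by $r^{-2}$.

We compare $2$-jets at our point of pairs consisting of a metric and the logarithm of a weight, ignoring additive constants in the latter. Let $J_0$ be the jet of the flat metric with constant weight. Let $J_0+J_*$ be the jet of the model, scaled by the constant $\epsilon(y_0)/r$. Then $|J_*|\le C\mu$. The jets of $(g,\log h)$ and $(g',\log h')$ are
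\begin{equation}\label{jets}
J_0+e\quad\text{and}\quad J_0+e+J_*+e',\qquad|e|\le r\rho^a,\quad|e'|\le\mu r\rho^a .
\end{equation}
The bound on $e$ holds because $g$ is Euclidean at $(y_0,0)$ and the data are moderate. For the bound on $e'$, note that $\pi^*g_S$, $Dv$ and $\log\epsilon$ differ from their frozen versions by $O(r\rho^a)$ in the rescaled $2$-jet. The same is true of $\tau/r$ wherever the $P_i$ depend on it. Each of these errors is multiplied by one of the $P_i$ or $\log h_*$, or by a rescaled derivative of these, and all such factors are $O(\mu)$. Since $d\log\epsilon$ is a constant multiple of $d\log\rho$, the exponent $a$ in \eqref{jets} does not depend on which power of $\rho$ we take for $\epsilon$. We now fix $R=\rho^{-a-1}$.

The tensor $\Ric_h$ is a smooth function $\mathcal R$ of the $2$-jet, and $\mathcal R(J_0)=0$. All the jets above lie in a fixed compact convex set on which the metrics are positive definite. Hence
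$$\big|\mathcal R(J_0+e+J_*+e')-\mathcal R(J_0+e)-\mathcal R(J_0+J_*)\big|\le C(|e||J_*|+|e'|)\le C\mu/\rho .$$
By Lemma \ref{model}, $\mathcal R(J_0+J_*)\geq C^{-1}\mu$. This dominates the error, and so
$$\Ric_{h'}(g')\geq\Ric_h(g)\qquad\text{for }\epsilon\le|v|\le R.$$

The second fundamental form of the face $t=0$ is also a smooth function of the jet. It vanishes at $J_0$ and is at least $C^{-1}\mu$ at $J_0+J_*$. The same argument gives $\II(g')\geq\II(g)$ on this part of the face. In the rescaled coordinates, the new face $|v|=\epsilon$ is $C^2$ close to the inner face of the model. Hence it has $\II(g')\geq(C\epsilon)^{-1}g'$.

On $R\le|v|\le2R$, the changes in $\Ric_h$ and $\II$ are at most $C(\epsilon/R)^{1/2}R^{-2}$. Choose $\epsilon$ to be so high a power of $1/\rho$ that this is less than half of the lower bounds in (ii). We also have $C^{-1}g\le g'\le Cg$ and $h'\le h$. So $(g',h')$ is admissible on the complement of $\{|v|<\epsilon\}$.

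It remains to return to the fixed domain $B_{c-1}$. The radial map
\begin{equation}\label{compress}
v\longmapsto\big(1-(1-\epsilon)\chi(|v|/2)\big)\,v
\end{equation}
is a moderate diffeomorphism, equal to $v\mapsto\epsilon v$ for $|v|\le2$ and to the identity for $|v|\geq4$. Pulling back, we get an admissible family on $B_c\setminus\{|v|<1\}$.

Near the corner put $x_i=\rho^Az_i$, with $A$ as in Lemma \ref{convex}. We claim that the domain $\{m(x_1,x_2)\geq0\}$ satisfies (ii). The rounded part of its boundary lies in $\{x_1,x_2\le1\}$. Let $X$ be tangent to it, and put $b=X(x_1-x_2)$. Then $Xx_1=m_2b$ and $Xx_2=-m_1b$. By Lemma \ref{convex} and \eqref{phi},
$$-\nabla^2\big(m(x_1,x_2)\big)(X,X)\geq\rho^{A-a}|X|^2+\big(-\phi''-\rho^{-1}m_1m_2\big)b^2\geq\rho^{A-a}|X|^2 .$$
The gradient of $m(x_1,x_2)$ has length at most $\rho^{A+a}$, so $\II\geq\rho^{-2a}g$. This proves the claim.

Finally, use \eqref{compress} with $z$ in place of $v$ and $\rho^{-A}$ in place of $\epsilon$. This map preserves $\rho$, and it is a moderate diffeomorphism from $B_{c-1}$ onto the rounded domain. The pull-back is the required family.
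\end{proof}

\subsection*{Closing up the boundary}
Using \eqref{Bc}, pull $\xi$ back to $B_2$. Fix a Euclidean structure and a metric connection $D$ on it, independent of $\rho$.

\begin{lemma}\label{cap}
Let $(g,h)$ be an admissible family on $B_2$. There is an exponent $K_0$ such that, if $K>K_0$, then $\xi\times\R^{l-l_0-1}$ has a complete metric of positive Ricci curvature.
\end{lemma}

\begin{proof}
Let $\beta:[0,\infty)\to[0,1]$ be the smooth function with $\beta(0)=0$ and $\beta=1$ on $[1,\infty)$ whose derivative is a multiple of $e^{-1/(1-x)}$ on $[0,1)$. Then $-\beta''\geq\beta'\geq0$. Put $\psi=\beta(x)$, where $x$ is given by Lemma \ref{convex} for $\partial B_2$. For large $A$,
\begin{equation}\label{psi}
\begin{split}
-\nabla^2\psi-2\,d\psi\cdot d\log h&\geq\beta'\big(\rho^{A-a}g+\tfrac12dx^2-2\,dx\cdot d\log h\big)\\
&\geq\tfrac12\beta'\rho^{A-a}g\geq\tfrac12\rho^{-2a}|d\psi|\,g .
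\end{split}
\end{equation}
Fix such an $A$. Then $\psi$ is moderate.

Give the total space of the bundle over $B_2$ the metric $\hat g=g+h^2|Dv|^2$, and consider the hypersurface
$$T=\{u=0\},\qquad u=|v|^2-\psi .$$
It is smooth and has no boundary, because $d\psi\neq0$ on $\partial B_2$. It is the sphere bundle over $B_2$ with the fibres over $\partial B_2$ collapsed. By \eqref{Bc} it is diffeomorphic to $\xi\times\R^{l-l_0-1}$. It is complete, since the projection to $B_2$ is proper and does not increase lengths.

Below, ``$h$ is small'' means that $h$ is less than a suitable power of $1/\rho$. Write a tangent vector of $T$ as $U=X+Z$, with $X$ horizontal and $Z$ vertical. All lengths are measured by $\hat g$. Tangency means $Z(|v|^2)=X\psi$. The formulas for a Riemannian submersion give
\begin{align*}
\hat\nabla^2|v|^2(U,U)&=2h^{-2}|Z|^2-2X(\log h)\,X\psi,\\
\hat\nabla^2\psi(U,U)&=\nabla^2\psi(X,X)+\langle\nabla\psi,\nabla\log h\rangle|Z|^2+O\big(h\rho^a|d\psi||X||Z|\big).
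\end{align*}
The last term comes from the curvature of $D$. If $h$ is small, \eqref{psi} and the Cauchy--Schwarz inequality yield
$$\hat\nabla^2u(U,U)\geq h^{-2}|Z|^2+\rho^{-a}|d\psi||X|^2 .$$
Moreover $|du|^2=4\psi h^{-2}+|d\psi|^2\le9h^{-2}$. Let $\nu$ be the unit normal of $T$, and let $\sigma=|d\psi|/|du|$ be the length of its horizontal part. We obtain
\begin{equation}\label{II}
\II_T(U,U)\geq\frac{|Z|^2}{3h}+\rho^{-a}\sigma|X|^2 .
\end{equation}
In particular all principal curvatures are nonnegative. The vertical tangent vectors form a space of dimension at least $q\geq2$, so at least two principal curvatures are $\geq1/(3h)$. It follows that
\begin{equation}\label{gauss}
(\operatorname{tr}\II_T)\,\II_T-\II_T^2\geq\frac1{3h}\II_T .
\end{equation}

To estimate the curvature of $\hat g$, use the fibre variable $v'=hv$. Then
$$\hat g=g+|Dv'-v'\,d\log h|^2 ,$$
whose coefficients are moderate, and $T\subset\{|v'|\le h\}$. So for small $h$ the curvature of $\hat g$ along $T$ is $O(\rho^a)$, and differs from its value at the zero section by $O(h\rho^a)$. The zero section is totally geodesic. There $\hat R(X,e,e,X)=-h^{-1}\nabla^2h(X,X)$ for each vertical unit vector $e$. Since the fibres have dimension $q+1$, we have
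$$\widehat\Ric(X,X)-\hat R(X,e,e,X)=\Ric_h(X,X)$$
on the zero section. The normal $\nu$ is within $2\sigma$ of a vertical unit vector. Therefore
$$\widehat\Ric(U,U)-\hat R(U,\nu,\nu,U)\geq\Ric_h(X,X)-\rho^a\big((h+\sigma)|X|^2+|X||Z|+|Z|^2\big).$$
Combining this with the Gauss equation, \eqref{II} and \eqref{gauss}, we find
\begin{align*}
\Ric_T(U,U)\geq{}&\big(\rho^{-a}-h\rho^a\big)|X|^2+\Big(\frac{\rho^{-a}}{3h}-\rho^a\Big)\sigma|X|^2\\
&-\rho^a|X||Z|+\Big(\frac1{9h^2}-\rho^a\Big)|Z|^2 .
\end{align*}
This is positive definite when $h$ is small.

We have required $h$ to be small finitely many times, so the condition $h\le\rho^{-K_0}$ suffices for some exponent $K_0$. If $K>K_0$, it follows from (iii) for large gauges.
\end{proof}

We can now make the choices in order. Consider the exponents arising in Lemma \ref{start}, in the $q-2$ applications of Lemma \ref{drill}, and in Lemma \ref{cap}. Only finitely many derivatives are used, and the exponents depend only on $n$ and $\Gamma$. In particular this is true of $K_0$. First fix an integer $K>K_0$. Next take any $l\geq l(n,\Gamma,K)$ as in Lemma \ref{start}, with $l>l_0+1$. Then choose the domains, collars and tubes. Last, choose a gauge large enough for the finitely many estimates used. This proves \eqref{goal}, and with it Theorem \ref{thm2}. \qed

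\begin{remark}
The complexity of $M$ affects the gauge but not the exponents. Geometrically, a large gauge stretches the shells $s^{-1}(I_j)$. Each compact piece of the topology of $M$ then appears only at a distance where the spheres have already become small enough for it. This is why $k_0$ does not depend on $M$.
\end{remark}

\end{document}
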